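\documentclass[12pt,letterpaper]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}

\newcommand{\rset}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Lt}[1]{\|#1\|_{L^2}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{algorithm}{Algorithm}[section]
\newtheorem{assumption}{Assumption}[section]

\title{A Decomposition Method for Separable Convex Optimization with Nearly Linear Work and Square-Root Depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

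\begin{document}
\maketitle

\noindent{\bf Abstract.} We give a randomized decomposition method for separable convex problems with $n$ variables and arbitrary closed convex blocks. A block is accessed only by minimizing it with a quadratic penalty. The method reaches accuracy $\epsilon$ after $\tilde O(n\log(1/\epsilon))$ such subproblems in total, arranged in $O(\sqrt n\log n\log(1/\epsilon))$ parallel rounds. It thus has the oracle complexity of the best sequential methods together with the iteration complexity of interior-point methods, although it uses no barrier, derivative or condition number. With $q$ processors the speedup is linear, up to logarithmic factors, for all $q\le\sqrt n$, and in the worst case more processors give no further polynomial gain.

\section{Introduction}

Can a decomposition method need as few coordination rounds as an interior-point method and as few subproblems as a cutting-plane method? We show that it can, for all separable convex problems, if the subproblems carry a quadratic penalty whose matrix is chosen by the method.

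Necoara and Suykens \cite{NecSuy:09} brought path following into Lagrangian decomposition by adding self-concordant barriers to the blocks. Their method needs a computable barrier for each local set, a compatible objective, and the Hessians of both. With the universal barrier \cite{NesNem:94}, $O(\sqrt n\log(1/\epsilon))$ Newton steps suffice in principle for any problem with $n$ variables. Evaluating such barriers from a black box is expensive, however: \cite{Don:22} quotes $\tilde O(\sum_i n_i^{3.5}\log(1/\epsilon))$ oracle calls for blocks of dimensions $n_i$. Dong, Jiang, Lee, Padmanabhan and Ye \cite{Don:22} reduced the total to $O(n\log(n/\epsilon))$ subgradient calls by combining barriers with cutting planes, but these calls are made one after another. Parallel methods based on Gaussian smoothing \cite{Bub:19,Car:23} have a depth that grows polynomially in $1/\epsilon$.

Splitting methods, such as the alternating direction method \cite{LioMer:79,EckBer:92} and the proximal center method \cite{NecSuy:08}, use quadratic penalties and are naturally parallel. Their dimension-free bounds are necessarily polynomial in $1/\epsilon$ \cite{WooSre:16}, and their linear rates depend on condition numbers \cite{GisBoy:17}. Many rules adapt the penalty, see e.g.\ \cite{HeYan:00,ZhaGao:26}. Methods that combine splitting or smoothed projections with path following \cite{LinMa:21,Dai:26,PerGou:26} again rely on an explicit barrier. We know of no published method for general convex blocks that has logarithmic dependence on $1/\epsilon$, nearly linear work and sublinear depth.

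In the present paper we solve the subproblems at randomly perturbed points. This defines a Gaussian average of the reflected proximal map. We steer the iterate and the penalty matrices so that both this average and its Jacobian stay close to zero. The main contributions are the following:\\
(i) We prove that one step which moves the iterate and the penalty matrices together acts on these two averages like a strongly monotone map (Theorem \ref{th_step}). This property takes the place of self-concordance.\\
(ii) We show that the averages can be tracked with nearly linearly many subproblems, although the Jacobian may have order $n^2$ entries (Section \ref{s_est}).\\
(iii) We obtain an algorithm with $\tilde O(n\log(1/\epsilon))$ subproblems and $\tilde O(\sqrt n\log(1/\epsilon))$ rounds, for any number and any sizes of blocks (Theorem \ref{th_main}).

Our oracle is stronger than a subgradient oracle, and we make no claim for the latter. For completeness we adapt known constructions to show that the stronger oracle still requires about $\sqrt n$ rounds.

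Several tools are borrowed. The coordinates are those of Minty \cite{Min:62}, and smoothing a projection by convolution goes back to Chen and Mangasarian \cite{CheMan:96}. The hyperbolic potential and the dyadic schedule of updates follow the robust interior-point method of Cohen, Lee and Song \cite{CohLee:21}. Our estimator combines a randomized range finder \cite{HalMar:11} with multilevel sampling \cite{Gil:08}.

Section \ref{s_pf} states the problem and the oracle. Section \ref{s_cent} develops the substitute for the central path. Section \ref{s_alg} contains the algorithm and its complexity, and Section \ref{s_apl} some applications.

We write $\|\cdot\|$ for the Euclidean and spectral norms and $\|\cdot\|_F$ for the Frobenius norm. A subscript $i$ selects the $i$th block. The letter $g$ denotes a standard Gaussian vector, and $\Lt{\Psi}:=(\E\|\Psi(g)\|^2)^{1/2}$. The notation $\tilde O$ hides powers of $\log n$ and of $\log\log(1/\epsilon)$. Arithmetic is exact.

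\section{Problem Formulation}
\label{s_pf}

We consider the problem
\begin{equation}
\label{scp}
f^*=\min_x\Big\{f(x):=\sum_{i=1}^N f_i(x_i):\ Bx:=\sum_{i=1}^N B_ix_i=b\Big\},
\end{equation}
where each $f_i:\rset^{n_i}\to\rset\cup\{+\infty\}$ is closed, proper and convex, and $n:=\sum_i n_i$. The data $B,b$ are known. A \textit{call} to block $i$, with a symmetric matrix $M\succ0$ and a vector $s$, returns
\begin{equation}
\label{oracle}
\xi=\arg\min_z\big\{f_i(z)+\tfrac12z^TMz-\langle s,z\rangle\big\}.
\end{equation}
It also yields the subgradient $\zeta=s-M\xi\in\partial f_i(\xi)$. A \textit{round} is a set of calls chosen before any of their answers is seen.

\begin{remark}
\label{r_model}
(i) Local constraints are included in $f_i$ through indicator functions. Coupling inequalities are handled by slack variables.\\
(ii) Local variables that do not enter the coupling constraints and range over a compact set can be minimized out. They then carry no penalty in \eqref{oracle} and do not count towards $n$.
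\end{remark}

Let $\cG:=\{(x,y):y\in\partial f(x)\}$ and $\cL:=\{(x,y):Bx=b,\ y\in\operatorname{range}B^T\}$. The points of $\cG\cap\cL$ are the primal-dual solutions, with $y=-B^T\lambda$ for a multiplier $\lambda$.

\begin{assumption}
\label{ass}
There is $p^*=(x^*,y^*)\in\cG\cap\cL$ with $\|p^*\|\le\rho$, and $\rho$ is known.
\end{assumption}

An \textit{$\epsilon$-solution} is a point of $\cG$ at distance at most $\epsilon$ from $\cL$.

We normalize the problem with one round. Calls with $M=I$, $s=0$ give $p^0=(x^0,y^0)\in\cG$ with $x^0+y^0=0$. By monotonicity, $\|p^*-p^0\|\le\|x^*+y^*\|\le2\rho$. We apply the map $p\mapsto(p-p^0)/(2\rho)$ to $\cG$ and $\cL$. This amounts to translating, tilting and scaling each $f_i$, so the oracle remains available. From now on we may therefore assume
\begin{equation}
\label{norm}
0\in\partial f(0),\qquad \cL=p^*+\ker B\times\operatorname{range}B^T,\qquad p^*\in\cG,\quad\|p^*\|\le1 .
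\end{equation}
Then $\langle\xi_i,\zeta_i\rangle\ge0$, and hence $\|(\xi_i,\zeta_i)\|\le\|\xi_i+\zeta_i\|$, for every $(\xi,\zeta)\in\cG$ and every $i$.

\section{Centered States and Their Stability}
\label{s_cent}

For $0<t\le1$ define the regularized graph
\[
\cG_t:=\{(\xi+t\zeta,\ \zeta+t\xi):(\xi,\zeta)\in\cG\}.
\]
It is the graph of $\nabla F_t$, where $F_t=(1-t^2)e_t+\frac t2\|\cdot\|^2$ and $e_t$ is the Moreau envelope of $f$ with parameter $t$. The function $F_t$ is $t$-strongly convex with a $1/t$-Lipschitz gradient. Thus the difference $(\Delta x,\Delta y)$ of any two points of $\cG_t$ satisfies
\begin{equation}
\label{strong}
\langle\Delta x,\Delta y\rangle\ge t\max\{\|\Delta x\|^2,\|\Delta y\|^2\}.
\end{equation}

A \textit{state} is a triple $(t,p,E)$ with $p=(x,y)\in\cL$ and $E=\diag(E_1,\dots,E_N)$ invertible. Put $\sigma:=\sqrt{t/n}$. The state assigns to a point $(x',y')$ the coordinates
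\[
u=E^{-1}(x'-x)/\sigma,\qquad v=E^T(y'-y)/\sigma,\qquad w=u+v,\qquad r=u-v .
\]
In the coordinates $(u,v)$, the set $\cG_t$ is the graph of the gradient of a block-separable convex function $\varphi$. In the coordinates $(w,r)$ it is therefore the graph of
\[
r=R(w):=2\operatorname{prox}_\varphi(w)-w .
\]
The map $R$ is block-separable and nonexpansive. It is a gradient, so its Jacobian is symmetric wherever it exists.

One call to block $i$ evaluates $R_i$. Indeed, with $Q=EE^T$, the point $(\xi+t\zeta,\zeta+t\xi)$ has coordinate $w$ exactly when $\zeta+M\xi=s$, where
\begin{equation}
\label{call}
M=(tI+Q)^{-1}(I+tQ),\qquad s=(tI+Q)^{-1}(x+Qy+\sigma Ew).
\end{equation}

The \textit{moments} of a Lipschitz map $\Psi$ are $\cM(\Psi):=(\E\Psi(g),\ \E\Psi(g)g^T)$. Integration by parts gives $\E\Psi(g)g^T=\E\nabla\Psi(g)$. We write $\cM(R)=(\bar r,G)$, so that $G$ is symmetric and block diagonal. For a pair $(h,H)$ of this form we set
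\[
\|(h,H)\|_F^2:=\|h\|^2+\|H\|_F^2,\qquad \|(h,H)\|_\infty:=\max_i\max\{\|h_i\|,\|H_i\|\}.
\]

\begin{definition}
A state is \textit{$\kappa$-centered} if $\|\cM(R)\|_\infty\le\kappa$.
\end{definition}

As an illustration, take a scalar block $x_i\ge0$ and ignore the regularization. Then $\bar r_i=0$ and $G_i=0$ mean that $x_i|y_i|=\sigma^2/(2\pi)$ and $E_i^2=x_i/|y_i|$. These are the usual central path and the usual primal-dual scaling.

\begin{lemma}
\label{l_gauss}
Let $\Psi$ be Lipschitz, and let $R$ be nonexpansive with moments $(\bar r,G)$. Then:\\
(i) $\|\cM(\Psi)\|_F\le\Lt\Psi$.\\
(ii) $\|\E R(g+a)-\bar r-Ga\|\le\|a\|^2/2$ for all $a$.\\
(iii) $\E R(g)R(g)^T\preceq\bar r\bar r^T+(I+GG^T)/2$.
\end{lemma}
\begin{proof}
(i) is Bessel's inequality for the orthonormal functions $1,g_1,g_2,\dots$

(ii) The Jacobian of $a\mapsto\E R(g+a)$ is $\E R(g+a)g^T$. By (i) it is within $\|a\|$ of $G$. Now integrate along the segment from $0$ to $a$.

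(iii) For a unit vector $e$, let $c_k$ be the squared norm of the Hermite component of degree $k$ of $\psi=\langle e,R\rangle$. Then $c_0=\langle e,\bar r\rangle^2$, $c_1=\|G^Te\|^2$ and $\sum_k kc_k=\E\|\nabla\psi\|^2\le1$. Hence $2\sum_{k\ge1}c_k\le c_1+1$.
\end{proof}

By (iii), a $\frac1{50}$-centered state satisfies, for every matrix $A$,
\begin{equation}
\label{second}
\Lt{AR_i}^2\le0.501\,\|A\|_F^2 .
\end{equation}
The next lemma shows that centered states are well scaled and nearly optimal.

\begin{lemma}
\label{l_cent}
Let $(t,p,E)$ be $\frac1{50}$-centered. Then:\\
(i) $\|E\|\le2/\sqrt t$ and $\|E^{-1}\|\le2/\sqrt t$.\\
(ii) $\langle x'-x,y'-y\rangle\ge-t$ for all $(x',y')\in\cG_t$.\\
(iii) $\|p\|\le8$.\\
(iv) The calls with $M=I$ and $s=(x+y)/(1+t)$ return $(\xi,\zeta)\in\cG$ with $\|(\xi,\zeta)-p\|\le14\sqrt t$.
\end{lemma}
\begin{proof}
(i) Let $A(w)=(I+\nabla R(w))/2$ be the Jacobian of $w\mapsto u$. From \eqref{strong} we get, almost everywhere and for all $z$,
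\[
t\|EAz\|^2\le\langle Az,(I-A)z\rangle\le z^TAz .
\]
Jensen's inequality gives $t\|E\bar Az\|^2\le z^T\bar Az$ for $\bar A=(I+G)/2$. Hence $tE^TE\preceq\bar A^{-1}\preceq4I$. The same argument with $I-A$ and $E^{-T}$ gives the second bound.

(ii) Fix a block $i$ and $w\in\rset^{n_i}$. Let $a$ be the projection of $w$ onto the ball of radius $1/2$, and let $\theta=\|w-a\|$. Lemma \ref{l_gauss}(ii) gives $\|\E R_i(g+a)\|\le1/2$. Nonexpansiveness gives
\[
\|R_i(w)-\E R_i(g+a)\|^2\le\E\|w-a-g\|^2=\theta^2+n_i .
\]
Therefore
\[
\|R_i(w)\|^2\le\big(\tfrac12+\sqrt{\theta^2+n_i}\big)^2\le(\theta+\tfrac12)^2+2n_i\le\|w\|^2+3n_i .
\]
Summing over the blocks, $\langle x'-x,y'-y\rangle=\sigma^2(\|w\|^2-\|r\|^2)/4\ge-\sigma^2n=-t$.

(iii) Let $p_t=(x_t,y_t):=(x^*+ty^*,y^*+tx^*)\in\cG_t$ and $D=(D_x,D_y):=p-p_t$. Take the point of $\cG_t$ with $x'=x-D_x/2$. By (ii) and \eqref{strong},
\[
\tfrac12\langle D_x,y-y'\rangle\ge-t,\qquad\tfrac12\langle D_x,y'-y_t\rangle\ge\tfrac t4\|D_x\|^2 .
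\]
Adding these gives $\langle D_x,D_y\rangle\ge t\|D_x\|^2/2-2t$. The point of $\cG_t$ with $y'=y-D_y/2$ gives the same bound with $\|D_y\|$. Thus $\langle D_x,D_y\rangle\ge t\|D\|^2/4-2t$.

On the other hand, $p$ and $p^*$ lie in $\cL$, so $\langle D_x+ty^*,D_y+tx^*\rangle=0$. Since $\langle x^*,y^*\rangle\ge0$, we get $\langle D_x,D_y\rangle\le t\|D\|$. It follows that $\|D\|\le6$ and $\|p\|\le6+\|p_t\|\le8$.

(iv) The point $(x',y')=(\xi+t\zeta,\zeta+t\xi)$ has $x'+y'=x+y$. By (ii), it is within $\sqrt{2t}$ of $p$. Its distance from $(\xi,\zeta)$ is $t\|(\xi,\zeta)\|\le t\|s\|\le12t$.
\end{proof}

We now change the state in two ways. The first is to decrease $t$.

\begin{lemma}
\label{l_drive}
Let $(t,p,E)$ be $\frac1{50}$-centered and $0<\alpha\le1/2$. The map $R'$ of the state $((1-\alpha)t,p,E)$ satisfies
\[
\Lt{R_i'-R_i}\le20\alpha\big(\sqrt{n_i}+\sqrt n\,\|p_i\|\big),\qquad\Lt{R'-R}\le180\,\alpha\sqrt n .
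\]
\end{lemma}
\begin{proof}
We work in block $i$ and omit the index on vectors. Let $q=(\xi+t\zeta,\zeta+t\xi)$ be the point with $w=g$, and let $(u,v)$ be its coordinates. Let $\tilde q$ be the point obtained from the same $(\xi,\zeta)$ with $(1-\alpha)t$ in place of $t$. By \eqref{norm} and Lemma \ref{l_cent}(i),
\[
\|\tilde q-q\|=\alpha t\|(\xi,\zeta)\|\le\sqrt2\,\alpha t\|q\|,\qquad\sqrt n\,\|q\|\le\sqrt n\,\|p\|+2\|(u,v)\| .
\]
The old coordinates of $\tilde q$ therefore differ from $(u,v)$ by at most $3\alpha\sqrt n\|q\|$. Its new coordinates $(\tilde u,\tilde v)$ are the old ones multiplied by $(1-\alpha)^{-1/2}\le1+\alpha$. Hence
\[
\|(\tilde u,\tilde v)-(u,v)\|\le10\alpha\big(\|(u,v)\|+\sqrt n\,\|p\|\big).
\]
Let $(\tilde w,\tilde r)=(\tilde u+\tilde v,\tilde u-\tilde v)$. Since $\tilde r=R'(\tilde w)$ and $R'$ is nonexpansive,
\[
\|R'(g)-R(g)\|\le\|\tilde w-g\|+\|\tilde r-R(g)\|\le2\|(\tilde u,\tilde v)-(u,v)\| .
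\]
By \eqref{second}, $\E\|(u,v)\|^2\le n_i$, which gives the first bound. The second follows from $\|p\|\le8$.
\end{proof}

The second change is the \textit{recentering step} along a pair $(h,H)$, with $H$ symmetric and block diagonal. Let $P$ be the orthogonal projector onto $\ker(BE)$. We keep $t$ and set
\begin{equation}
\label{step}
x^+=x+\sigma EPh,\qquad y^+=y-\sigma E^{-T}(I-P)h,\qquad E^+=Ee^H .
\end{equation}
Then $p^+\in\cL$. Computing $Ph$ takes one linear system with matrix $\sum_iB_iE_iE_i^TB_i^T$, which has the form of the Newton system in \cite{NecSuy:09}. The following theorem is the main result of this section. It says that the step moves the moments against $(h,H)$, whatever the functions $f_i$ are.

\begin{theorem}
\label{th_step}
Let the state be $\frac1{50}$-centered and $\|(h,H)\|_F=\eta\le10^{-3}$. Put $a=(2P-I)h$ and $\eta_i^2=\|a_i\|^2+\|h_i\|^2+\|H_i\|_F^2$. The map $R^+$ after the step \eqref{step} satisfies\\
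(i) $\Lt{R_i^+-R_i}\le3\eta_i$, where $\sum_i\eta_i^2\le2\eta^2$;\\
(ii) $\big\langle(h,H),\ \cM(R^+)-\cM(R)\big\rangle\le-\eta^2/25$.
\end{theorem}
\begin{proof}
We have $\|a\|=\|h\|$, which gives the bound on $\sum_i\eta_i^2$. The new coordinates of a point are $u^+=e^{-H}(u-Ph)$ and $v^+=e^H(v+(I-P)h)$. Equivalently,
\[
w^+=\cosh H\,(w-a)-\sinh H\,(r-h),\qquad r^+=\cosh H\,(r-h)-\sinh H\,(w-a).
\]
Solving for $w$ and $r^+$ gives
\[
w-a=\sech H\,w^++\tanh H\,(r-h),\qquad r^+=\sech H\,(r-h)-\tanh H\,w^+ .
\]
Take the point of $\cG_t$ with $w^+=g$, and put $\chi=R(w)-R(g)$. Then
\begin{equation}
\label{expand}
w-g=a+HR(g)+e,\qquad R^+(g)-R(g)=\chi-h-Hg+e',
\end{equation}
with remainders
\begin{align*}
e&=(\sech H-I)g+(\tanh H-H)R(g)+\tanh H\,(\chi-h),\\
e'&=(\sech H-I)(R(g)+\chi-h)-(\tanh H-H)g .
\end{align*}
All these are Lipschitz functions of $g$, so they have finite $L^2$ norms.

We use $|\sech s-1|\le s^2/2$, $|\tanh s-s|\le|s|^3/3$ and \eqref{second}. They give $\Lt{e_i}\le\eta(2\eta_i+\Lt{\chi_i})$. Since $\|\chi_i\|\le\|w_i-g_i\|$, we get $\Lt{\chi_i}\le\sqrt2\,\eta_i+\Lt{e_i}$. Therefore
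\[
\Lt{\chi_i}\le1.5\,\eta_i,\qquad\Lt{e_i}\le4\eta\eta_i,\qquad\Lt{e_i'}\le\eta\eta_i .
\]
With \eqref{expand} this proves (i). It also gives $\Lt e\le6\eta^2$ and $\Lt{e'}\le2\eta^2$.

For (ii), note that $\langle(h,H),\cM(\Psi)\rangle=\E\langle h+Hg,\Psi(g)\rangle$ and $\Lt{h+Hg}=\eta$. By \eqref{expand}, the left side of (ii) is at most
\[
X-\eta^2+2\eta^3,\qquad X:=\E\langle h+Hg,\chi\rangle .
\]
It suffices to show $X\le0.955\,\eta^2$. Write $\|H\|_F=\theta\eta$.

If $\theta\ge1/2$, then \eqref{second} and $\|H\bar r\|\le\|H\|_F/50$ give
\[
\Lt{a+HR}^2\le\big(1-\theta^2+0.02+0.501\,\theta^2\big)\eta^2\le(0.947\,\eta)^2 .
\]
Hence $X\le\eta\Lt\chi\le\eta\Lt{w-g}\le(0.947+6\eta)\eta^2$.

If $\theta<1/2$, split $\chi=\chi'+\chi''$ with $\chi'=R(g+a)-R(g)$. Lemma \ref{l_gauss}(ii) gives $\|\E\chi'\|\le\eta/50+\eta^2/2$. Moreover $\Lt{\chi'}\le\eta$, and
\[
\Lt{\chi''}\le\Lt{w-g-a}\le0.71\,\theta\eta+6\eta^2 .
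\]
Hence
\[
X=\langle h,\E\chi'\rangle+\E\langle Hg,\chi'\rangle+\E\langle h+Hg,\chi''\rangle\le(0.02+1.71\,\theta+7\eta)\eta^2\le0.89\,\eta^2 .\qedhere
\]
\end{proof}

\section{A Parallel Path-Following Decomposition Method}
\label{s_alg}

\subsection{The Path-Following Algorithm}

We represent a pair $(h,H)$ by the symmetric matrix
\[
Z(h,H):=\diag\big(H_1,J(h_1),\dots,H_N,J(h_N)\big),\qquad J(z):=\frac1{\sqrt2}\begin{bmatrix}0&z\\z^T&0\end{bmatrix},
\]
of order $D=2n+N\le3n$. The map $Z$ is linear and preserves $\|\cdot\|_F$, and
\[
\|Z(h,H)\|\le\|(h,H)\|_\infty\le\sqrt2\,\|Z(h,H)\| .
\]
Its range is closed under odd matrix functions, because $J(z)^3=\frac12\|z\|^2J(z)$. We fix the parameters
\[
\Lambda=150\ln(24n),\qquad\delta=10^{-4}/\Lambda,\qquad\eta=\delta/10,\qquad\alpha=10^{-5}\eta/\sqrt n .
\]

\begin{algorithm}(Path Following)\\
\label{alg_pf}
Step 0. Normalize as in \eqref{norm}. Set $t=1$ and $E=I$, and let $p$ be the unique point of $\cL$ with $x=y$.\\
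Step 1. Obtain a pair $\tilde\cM$ with $\|\tilde\cM-\cM(R)\|_\infty\le\delta$ from Algorithm \ref{alg_est}. Put $\tilde S=\sinh(\Lambda Z(\tilde\cM))$.\\
Step 2. Replace $t$ by $(1-\alpha)t$.\\
Step 3. If $\tilde S\ne0$, make the step \eqref{step} along the pair with $Z(h,H)=\eta\tilde S/\|\tilde S\|_F$.\\
Step 4. If $28\rho\sqrt t>\epsilon$, go to Step 1. Otherwise output the point $(\xi,\zeta)$ of Lemma \ref{l_cent}(iv), in the original variables.
\end{algorithm}

Since $\cG_1$ is the diagonal, the initial state has $R\equiv0$. For $\epsilon\le\rho$ the number of iterations is
\[
T=O\big(\sqrt n\,\log(2n)\log(2\rho/\epsilon)\big).
\]

\begin{theorem}
\label{th_path}
As long as the estimates in Step 1 have the stated accuracy, the state is $\frac1{100}$-centered after every iteration. If all of them do and $\epsilon\le\rho$, the output $(x,y)$ is an $\epsilon$-solution with $|f(x)-f^*|\le38\rho\epsilon$.
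\end{theorem}
\begin{proof}
Let $Z=Z(\cM(R))$ and $\Phi=\tr\cosh(\Lambda Z)$. We show by induction that $\Phi\le4D$. This gives $\|Z\|\le\ln(24n)/\Lambda=1/150$, and so the state is $\frac1{100}$-centered. Initially $\Phi=D$.

Put $S=\sinh(\Lambda Z)$ and $K=\|\cosh(\Lambda Z)\|_F$. Then
\[
K^2=\|S\|_F^2+D,\qquad\Phi/\sqrt D\le K\le\Phi .
\]
For symmetric $A,A'$ we have $e^{A'}-e^A=\int_0^1e^{sA'}(A'-A)e^{(1-s)A}\,ds$. H\"older's inequality for Schatten norms and Weyl's inequality then give
\[
\|e^{A'}-e^A\|_F\le\|A'-A\|\,e^{\|A'-A\|}\|e^A\|_F .
\]
We apply this to $A=\pm\Lambda Z$ and $A'=\pm\Lambda Z(\tilde\cM)$, and obtain $\|\tilde S-S\|_F\le6\Lambda\delta K$.

Let $\Delta_1$ and $\Delta_2$ be the changes of $Z$ in Steps 2 and 3, and let $\Delta=\Delta_1+\Delta_2$. Lemmas \ref{l_gauss}(i) and \ref{l_drive} give $\|\Delta_1\|_F\le0.0018\,\eta$, so the intermediate state is $\frac1{50}$-centered. Theorem \ref{th_step} then gives
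\[
\|\Delta_2\|_F\le3\sqrt2\,\eta,\qquad\|\Delta\|_F\le5\eta,\qquad\langle\tilde S,\Delta_2\rangle\le-\eta\|\tilde S\|_F/25 .
\]
We now use the Golden--Thompson inequality $\tr e^{A+A'}\le\tr(e^Ae^{A'})$, together with $e^{A'}\preceq I+A'+A'^2$ for $\|A'\|\le1$. The new value of the potential satisfies
\begin{align*}
\Phi^+-\Phi&\le\Lambda\langle S,\Delta\rangle+\Lambda^2K\|\Delta\|_F^2\\
&\le\Lambda\eta\big(-\|S\|_F/25+(31\Lambda\delta+0.0018+25\Lambda\eta)K\big)\\
&\le\Lambda\eta\big(K/100-\|S\|_F/25\big).
\end{align*}
If $\Phi\ge2D$, then $K^2\ge4D$, so $\|S\|_F\ge K/2$ and $\Phi^+\le\Phi$. Otherwise $\Phi^+\le2\Phi\le4D$. This completes the induction.

We return to the original variables. By Lemma \ref{l_cent}(iii) and (iv), the output is within $\epsilon$ of a point $p=(\bar x,\bar y)\in\cL$ with $\|p-p^*\|\le18\rho$. Both $y^*$ and $\bar y$ are orthogonal to $\bar x-x^*$. Convexity therefore gives
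\[
-\rho\epsilon\le\langle y^*,x-\bar x\rangle\le f(x)-f^*\le\langle y-\bar y,x-x^*\rangle+\langle\bar y,x-\bar x\rangle\le38\rho\epsilon .\qedhere
\]
\end{proof}

\subsection{Tracking the Moments with Nearly Linear Work}
\label{s_est}

Estimating $G_i$ from scratch takes about $n_i$ calls, which is too many for every iteration. However, Lemma \ref{l_drive} and Theorem \ref{th_step} bound the change of the whole map $R_i$ in $L^2$, and not only the change of its moments. The next lemma shows that a map with small $L^2$ norm has cheap moments, almost regardless of the dimension.

\begin{lemma}
\label{l_est}
Let $\Psi:\rset^d\to\rset^d$ be $2$-Lipschitz with $\Lt\Psi\le F$, where $F\ge1$, and let $W=\E\Psi(g)g^T$ be symmetric. Let $0<\gamma,\beta\le1/2$. One round of
\[
O\big(F^2\gamma^{-6}\log^4(2dF/\gamma)\log(1/\beta)\big)
\]
evaluations of $\Psi$ yields a vector and a symmetric matrix that, with probability at least $1-\beta$, are within $\gamma$ of $\E\Psi(g)$ and of $W$ in the norm $\|\cdot\|$.
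\end{lemma}
\begin{proof}
Below, $C$ and $c$ are absolute constants. We use the following bound \cite[Theorem I]{Tro:16}. If $S_1,\dots,S_k$ are independent centered $d\times d$ matrices, then
\[
\E\Big\|\sum_jS_j\Big\|\le C\sqrt{\nu\log(2d)}+C\log(2d)\big(\E\max_j\|S_j\|^2\big)^{1/2},
\]
where $\nu=\max\{\|\sum_j\E S_jS_j^T\|,\|\sum_j\E S_j^TS_j\|\}$.

Let $X,Y$ be centered $2$-Lipschitz functions of $g$ with $L^2$ norms at most $F'\ge1$. Take independent copies $(X_j,Y_j)$ and put $S_j=X_jY_j^T-\E XY^T$. By Gaussian concentration, $\E\|X\|^4\le CF'^4$ and $\E\langle e,X\rangle^4\le C$ for unit vectors $e$, and the same holds for $Y$. So $\nu\le CkF'^2$ by Cauchy--Schwarz. Concentration also gives $(\E\max_j\|S_j\|^2)^{1/2}\le C(F'^2+\log 2k)$. Hence, for $0<\omega\le1$,
\begin{equation}
\label{conc}
\E\Big\|\frac1k\sum_jX_jY_j^T-\E XY^T\Big\|\le\omega\quad\text{for}\quad k=\big\lceil CF'^2\omega^{-2}\log^2(2dF'/\omega)\big\rceil .
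\end{equation}

Now let $X(g)=(\Psi(g)-\Psi(-g))/2$. This map is centered and $2$-Lipschitz, with $\Lt X\le F$ and $\E Xg^T=W$. Draw $k_1$ samples of $X$, with $k_1$ given by \eqref{conc} for $Y=X$ and $\omega=c\gamma^2$. Let $\Pi$ be the orthogonal projector onto their span.

With probability at least $0.9$, the empirical second moment matrix is within $(\gamma/12)^2$ of $\E XX^T$. It vanishes on $\ker\Pi$. So every unit vector $e\in\ker\Pi$ satisfies
\[
\|We\|^2=\|\E\langle e,X\rangle g\|^2\le\E\langle e,X\rangle^2\le(\gamma/12)^2 .
\]
Since $W$ is symmetric, this gives $\|W-\Pi W\Pi\|\le\gamma/6$.

Next, $\Pi W\Pi=\E(\Pi X)(\Pi g)^T$, and both factors have $L^2$ norm at most $\sqrt{k_1}$. We apply \eqref{conc} to fresh samples, with $F'=\sqrt{k_1}$ and $\omega=c\gamma$, and symmetrize the average. With probability at least $0.9$ the result is within $\gamma/6$ of $\Pi W\Pi$. Finally, the mean of $CF^2/\gamma^2$ samples of $\Psi$ is within $\gamma/3$ of $\E\Psi(g)$ with probability at least $0.9$.

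Thus both errors are at most $\gamma/3$ with probability at least $0.7$. We repeat the procedure $O(\log(1/\beta))$ times and select an estimate that is within $2\gamma/3$ of more than half of the estimates. With probability at least $1-\beta$ one exists and has error at most $\gamma$. No evaluation point depends on an earlier answer, so one round suffices.
\end{proof}

In each iteration the algorithm can compute the numbers
\[
s_i:=20\alpha\big(\sqrt{n_i}+\sqrt n\,\|p_i\|\big)+3\eta_i ,
\]
where $p$ is the point before Step 3, and $\eta_i=0$ if no step is made. If the iteration starts at a $\frac1{100}$-centered state, then it changes $R_i$ by at most $s_i$ in $L^2$, and
\begin{equation}
\label{odo}
\Big(\sum_is_i^2\Big)^{1/2}\le5\eta=\delta/2 .
\end{equation}
A block is called only when these numbers have added up. Put $\ell_i=\lceil\frac12\log_2n_i\rceil$ and $\gamma_i=\delta/(2\ell_i+2)$. Let $R_i^{(j)}$ be the map of block $i$ at its $j$th refresh, and $\tilde\cM_i^{(j)}$ the estimate made then. We start from $R_i^{(0)}\equiv0$ and $\tilde\cM_i^{(0)}=0$. Earlier maps can still be evaluated, by using the stored state in \eqref{call}.

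\begin{algorithm}(Moment Tracking, for all blocks $i$ in parallel)\\
\label{alg_est}
Step 1. If the sum of the $s_i$ since the last refresh is at most $\delta/2$, return the last estimate.\\
Step 2. Otherwise start a new refresh, say the $j$th. Let $l$ be the largest integer $l\le\ell_i$ such that $2^l$ divides $j$.\\
Step 3. Apply Lemma \ref{l_est} with $F=2^l$, accuracy $\gamma_i$ and failure probability $\beta/(NT)$, as follows. If $l=\ell_i$, estimate the moments of $R_i^{(j)}$. If $l<\ell_i$, estimate the moments of $R_i^{(j)}-R_i^{(j-2^l)}$ and add $\tilde\cM_i^{(j-2^l)}$. Return the result as $\tilde\cM_i^{(j)}$.
\end{algorithm}

We can now state the main result of the paper.

\begin{theorem}
\label{th_main}
Let Assumption \ref{ass} hold, and let $0<\epsilon\le\rho$ and $0<\beta\le1/2$. With probability at least $1-\beta$, Algorithm \ref{alg_pf} returns an $\epsilon$-solution $(x,y)$ of \eqref{scp} with $|f(x)-f^*|\le38\rho\epsilon$, using
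\[
T+2=O\big(\sqrt n\,\log(2n)\log(2\rho/\epsilon)\big)\ \text{rounds}
\]
and, summed over all blocks,
\[
O\big(n\log^{17}(2n)\,\log(2\rho/\epsilon)\,\log(NT/\beta)\big)\ \text{calls}.
\]
\end{theorem}
\begin{proof}
We argue by induction on the iterations. Suppose that all earlier applications of Lemma \ref{l_est} succeeded and that all earlier estimates had accuracy $\delta$. By Theorem \ref{th_path}, the current state and all earlier ones are $\frac1{100}$-centered.

By \eqref{odo}, consecutive maps $R_i^{(j)}$ differ by at most $\delta$ in $L^2$. Hence $\Lt{R_i^{(j)}-R_i^{(j-2^l)}}\le2^l$. By \eqref{second}, $\Lt{R_i^{(j)}}\le\sqrt{n_i}\le2^{\ell_i}$. In both cases of Step 3 the map is $2$-Lipschitz and has a symmetric moment matrix, so Lemma \ref{l_est} applies.

Suppose that these applications succeed as well. Passing from $j$ to $j-2^l$ either reaches $0$ or raises the power of two that divides the index. So $\tilde\cM_i^{(j)}$ is a sum of at most $\ell_i+1$ estimates, and its error is at most $(\ell_i+1)\gamma_i=\delta/2$. A block that is not refreshed has moved by at most $\delta/2$ in $L^2$ since its last refresh. By Lemma \ref{l_gauss}(i), its moments have moved by no more than that. Thus the current estimate has accuracy $\delta$.

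Lemma \ref{l_est} is applied at most $NT$ times. So with probability at least $1-\beta$ all applications succeed, and Theorem \ref{th_path} gives the claims on the output. Each iteration uses at most one round, and the normalization and the output use one each.

It remains to count the calls. A refresh with index $l$ costs $4^l\Gamma$ calls, where $\Gamma=O(\log^{16}(2n)\log(NT/\beta))$. Let $m_i$ be the number of refreshes of block $i$. At most $m_i/2^l$ of them have index $l$, so the block receives at most
\[
\Gamma m_i\sum_{l\le\ell_i}2^l\le4\Gamma m_i\sqrt{n_i}
\]
calls. Let $s_{ik}$ be the value of $s_i$ in iteration $k$. Then $m_i\le(2/\delta)\sum_ks_{ik}$. By Cauchy--Schwarz and \eqref{odo},
\[
\sum_im_i\sqrt{n_i}\le\frac2\delta\sum_{k=1}^T\sqrt n\,\Big(\sum_is_{ik}^2\Big)^{1/2}\le\sqrt n\,T .
\]
The total is therefore at most $4\Gamma\sqrt n\,T+2N$.
\end{proof}

Splitting each round into batches of $q$ calls gives the following tradeoff.

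\begin{corollary}
\label{c_q}
With at most $q$ calls per round, an $\epsilon$-solution is found with probability at least $1-1/(2n)$ in $\tilde O\big((n/q+\sqrt n)\log(2\rho/\epsilon)\big)$ rounds.
\end{corollary}

\subsection{A Lower Bound on the Number of Rounds}

The term $\sqrt n$ in Corollary \ref{c_q} cannot be removed, even for two blocks. The construction combines the hidden chain of Nemirovski \cite{Nem:94}, its division between two agents \cite{ArjSha:15,WooSre:16}, and a wall in the spirit of \cite{Bub:19}.

\begin{proposition}
\label{p_lb}
Let $Q\ge d\ge4$. Consider a randomized method that makes at most $Q$ calls in at most $\frac1{64}\sqrt{d/\ln Q}-3$ rounds. There is a problem \eqref{scp} with two blocks in $\rset^d$, the constraint $x_1=x_2$ and $\rho=O(\sqrt d)$, on which its output $z$ satisfies $f_1(z)+f_2(z)>f^*+d^{-1/2}$ with probability at least $3/4$.
\end{proposition}
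\begin{proof}
Put $\theta=8\sqrt{\ln Q/d}$ and $K=\lfloor1/(8\theta)\rfloor$. The method has at most $K-2$ rounds, and we may assume $K\ge2$. Let $v_1,\dots,v_K$ be uniformly random orthonormal vectors, and write $z_j=\langle v_j,z\rangle$. For $k\le K$ and $i=1,2$ define
\[
U^k=\{a:\|a\|\le1,\ |a_j|\le\theta\ \text{for }j\le k\},
\]
\[
C_i^k=\operatorname{conv}\big(U^k\cup\{(v_j-v_{j+1})/\theta:\ j<k,\ j\equiv i\bmod2\}\big).
\]
Let $\phi_i^k$ be the support function of $C_i^k$. We take $f_1=\phi_1^K-z_1+\frac12\|z\|^2$ and $f_2=\phi_2^K$. The functions $\phi_i^K$ are nonnegative and $O(\sqrt d)$-Lipschitz. Hence $\|z^*\|\le2$ and $\rho=O(\sqrt d)$.

Consider a modified run in which the calls to block $i$ in round $\tau$ are answered with $\phi_i^k$ in place of $\phi_i^K$. Here $k\in\{\tau,\tau+1\}$ is chosen with $k\not\equiv i\bmod2$. By induction, such a call and its answer $z$ depend only on $v_1,\dots,v_k$ and the coins of the method. The optimality condition for $z$ provides a vector $c\in C_i^k$ with $\langle c,z\rangle=\phi_i^k(z)$. Write $c$ as a convex combination of some $a\in U^k$ and the other generators, using no further information. Let $z_\perp$ be the component of $z$ orthogonal to $v_1,\dots,v_k$.

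For each $j>k$, each of the inequalities
\[
|a_j|\le\theta,\qquad|z_j|\le\theta\|z_\perp\|/2
\]
fails with probability at most $2e^{-d\theta^2/16}=2Q^{-4}$. The same holds for the inequality $|z_K|\le\theta\|z\|/2$ at the output. With probability at least $3/4$ none of them fails.

In that case $a\in U^K$, so $c\in C_i^K$. Every omitted generator $(v_j-v_{j+1})/\theta$ has $j>k$, so its inner product with $z$ is at most $\|z_\perp\|\le\phi_i^k(z)$. Since also $U^K\subseteq U^k$, we get $\phi_i^K(z)\le\langle c,z\rangle$. Thus $c\in\partial\phi_i^K(z)$, and $z$ is also the true answer. The modified run is therefore the true run.

Since $K\theta\le1/8$, we have $\phi_1^K+\phi_2^K\ge z_1-z_K$ everywhere. So the output has value at least $\frac12\|z\|^2-\theta\|z\|/2\ge-\theta^2/8$. The point $\sum_jv_j/(2K)$ has value at most $\theta-3/(8K)\le-1/(4K)$. The difference exceeds $d^{-1/2}$. Averaging over the $v_j$ gives a fixed instance.
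\end{proof}

On these instances Theorem \ref{th_main}, with $\epsilon$ a small multiple of $1/d$, attains the accuracy $d^{-1/2}$ at $z=x_1$. Its number of rounds is thus optimal up to logarithmic factors among methods with polynomially many calls. The number of calls is nearly optimal when the blocks have bounded size, since in general every block must be called. For large blocks we do not prove a matching lower bound on the calls.

\section{Applications with Separable Structure}
\label{s_apl}

\subsection{Distributed Model Predictive Control}

Consider linear subsystems that interact through interconnection signals. Let block $i$ consist of the signals that subsystem $i$ sends and receives over the horizon. The coupling constraints equate the two copies of each signal. If the local states and inputs range over compact convex sets, they can be minimized out as in Remark \ref{r_model}(ii). A call is then a local control problem with a quadratic penalty on the signals.

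Whenever a primal-dual solution exists, Theorem \ref{th_main} applies with $n$ equal to the total number of these copies. The stage costs and terminal sets may be any closed convex functions and sets. Neither they nor their barriers have to be disclosed to the coordinator.

\subsection{Network Optimization}

In routing with $N$ commodities and $m$ links, each commodity is a block of dimension $m$ and each link load is a scalar block, so $n=(N+1)m$. The link costs need not satisfy the compatibility condition of \cite{NecSuy:09}. For example, they may be piecewise linear. The method solves $\tilde O(Nm\log(\rho/\epsilon))$ single-commodity or scalar problems with quadratic penalties, in $\tilde O(\sqrt{Nm}\log(\rho/\epsilon))$ rounds.

\subsection{Intersection of Two Convex Sets}

Let two closed convex sets in $\rset^d$ have a common point of norm at most $\rho$. Take their indicator functions as blocks, with the constraint $x_1=x_2$. Assumption \ref{ass} holds with $y^*=0$ and radius $\sqrt2\rho$, even if the intersection has empty interior. A call is a projection in a Euclidean norm chosen by the method. So $\tilde O(d\log(\rho/\epsilon))$ projections in $\tilde O(\sqrt d\log(\rho/\epsilon))$ rounds produce a point of each set, at distance at most $\epsilon$ from each other.

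\section{Conclusions}

Quadratically penalized subproblems are enough to follow a central path for any separable convex problem, and nearly linearly many of them suffice. Both facts come from the nonexpansiveness of the reflected proximal map. It makes the recentering step monotone, and it keeps successive maps close in $L^2$, so that their differences are cheap to learn. We have not optimized the constants or the logarithmic factors, and we make no claim about practical performance. We leave open whether the same two bounds can be attained together with a subgradient oracle, and whether $\sqrt n$ can be replaced by the square root of the number of coupling constraints without increasing the work.

\end{document}
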